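\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{Cof}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}\par\smallskip}

\begin{document}
\title{Approximation of three-dimensional bi-Sobolev homeomorphisms\\ and their inverses up to the Dirichlet exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Iwaniec, Kovalev and Onninen asked whether a Sobolev homeomorphism with Sobolev inverse can be approximated by diffeomorphisms whose inverses converge too. We give a positive answer in three dimensions for the Dirichlet exponent: if $f$ and $f^{-1}$ belong to $W^{1,2}$, then both are strong $W^{1,2}$ limits along one sequence of diffeomorphisms. This holds on compact subsets of arbitrary domains, and up to the boundary under pure displacement conditions. The same is true for all exponents $1\le p,q\le 2$ if both maps have finite distortion. In particular, the total harmonic energy has no Lavrentiev gap between homeomorphisms and diffeomorphisms. The proof deforms the graph of $f$ along a triangulation of the source and one of the target. Their mesh sizes are balanced against each other, and their vertices are chosen with the Lov\'asz local lemma.
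\end{abstract}

\section{Introduction}
We study the approximation of invertible deformations by smooth ones, in a topology that treats a deformation and its inverse alike. Let $f:\Omega\to\Omega'$ be a homeomorphism between open subsets of $\R^3$, with $f\in W^{1,p}$ and $f^{-1}\in W^{1,q}$. The problem is to find diffeomorphisms $g_k$ such that
\begin{equation}\label{eq:goal}
g_k\to f\ \text{ in }W^{1,p}\qquad\text{and}\qquad g_k^{-1}\to f^{-1}\ \text{ in }W^{1,q}.
\end{equation}

The second condition is essential in elasticity. For an orientation-preserving diffeomorphism $g$, the sum of the two Sobolev energies is
\begin{equation}\label{eq:energy}
\int_\Omega |Dg|^p+\frac{|\cof Dg|^q}{(\det Dg)^{q-1}}\,dx .
\end{equation}
If $q>1$ this density blows up when a volume is flattened, so convergence of the $g_k$ alone does not control it. For $p=q=2$ it is the total harmonic energy of \cite{IO}. The question of whether \eqref{eq:goal} can be achieved is among the open problems of \cite{IKO}. Iglesias \cite[Sec.~4]{Igl} identifies the lack of such an approximation as an obstacle in the analysis of symmetric shape matching energies, and records it as open in all three-dimensional cases.

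In Theorem \ref{thm:local} we prove \eqref{eq:goal} for $p=q=2$ on every relatively compact open subset of $\Omega$, with no further assumption on $f$. The same theorem covers all $1\le p,q\le2$ when $f$ and $f^{-1}$ have finite distortion. In Theorem \ref{thm:global} we obtain convergence on the whole of a Lipschitz domain for deformations that fix its boundary, with approximations that fix it too. Corollary \ref{cor:gap} deduces the absence of a Lavrentiev gap.

The construction rests on counting. We triangulate source and target, and count how often the image of a source edge crosses a target face and how often the preimage of a target edge crosses a source face. In Section \ref{sec:PL} we replace $f$ by a piecewise linear homeomorphism with no more crossings, about whose derivatives nothing is known. In Section \ref{sec:graph} we deform its graph so that the uncontrolled part is moved into small balls, where its cost vanishes. What remains consists of standard blocks, whose energy in both directions is bounded in terms of the crossing numbers.

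This bound is quadratic in the crossing numbers, while averaging over the positions of the triangulations only controls their mean. Refining one mesh helps in one direction and hurts in the other. Section \ref{sec:mesh} resolves this conflict. We refine both meshes until no cell of one receives many cells of the other, apart from concentrated clusters, and a counting argument shows that the process stops. The local lemma then gives positions with second moment bounds in both directions.

We do not treat exponents larger than $2$, which include the exponents $p>3$ used in the model of \cite{Igl}. This and the other limitations are discussed at the end of Section \ref{sec:main}.

\subsection{Related work}
Approximation of the map alone is the Ball--Evans problem, see \cite{Ball,Hencl}. It was solved in the plane in \cite{IKO,HP}, and there are counterexamples in dimension four and higher \cite{CHT}. Two recent preprints of OpenAI \cite{OA1,OA2} solve it in three dimensions for all finite $p$. Both state explicitly that they make no claim about convergence of the inverses.

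Convergence of the inverses was obtained in the plane by Daneri and Pratelli \cite{DP} for bi-Lipschitz maps, and by Pratelli \cite{Pra} for $p=q=1$. In three dimensions, V\"ais\"al\"a \cite{Vai} approximates bi-Lipschitz maps uniformly by piecewise linear ones with controlled constants. Campbell, D'Onofrio and V\'itek \cite{CDV} prove \eqref{eq:goal} when $f$ is already piecewise linear, and we use their result in the last step. We know of no earlier result that gives \eqref{eq:goal} for general three-dimensional maps with $p,q>1$.

The work closest in method is \cite{OA1}. It also counts crossings with a randomly placed target complex, makes them regular by local topological changes, fills tetrahedra radially, and parametrizes faces conformally when $p=2$. Its constructions control only the direct map, and we use none of its results. Our deformation of the graph is a version of the Federer--Fleming construction \cite{FF} for a product of two complexes. The counting in Lemma \ref{lem:balance} is related to complexity bounds for mesh refinement \cite{BDD} and for well-separated pairs \cite{CK}. The surgeries of Section \ref{sec:PL} are standard in three-manifold topology.

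\subsection{Notation}
\begin{itemize}
\item Objects in the target carry a prime. Every definition and statement has a \emph{mirror image}, obtained by exchanging $f,p$ with $f^{-1},q$. We usually write only one of the two.
\item A map has \emph{finite distortion} if $Df=0$ almost everywhere on $\{\det Df=0\}$.
\item PL means piecewise affine on a locally finite triangulation. Edges, triangular faces and tetrahedra are denoted by $e$, $F$ and $Q$, and general simplices by $\sigma$.
\item Three small parameters $\eta,\theta,\eps$ are chosen in this order, and a compact set $E$ is chosen with $\eta$. Constants $C,c$ depend on none of these. Constants $C_E,c_E$ may depend on $E$ and on the map $f_0$ of Lemma \ref{lem:lusin}, but not on $\theta$ or $\eps$. The symbol $o(1)$ refers to $\eps\to0$.
\end{itemize}
We freely use general position, collars, the PL Schoenflies theorem in dimensions two and three, and extension of PL homeomorphisms from spheres to balls by coning \cite{Moise,RS}. We also use the following results.
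\begin{itemize}
\item[(F1)] A homeomorphism between open subsets of $\R^3$ can be approximated, within any positive continuous tolerance, by a PL homeomorphism between the same sets \cite[Ch.~36]{Moise}.
\item[(F2)] Suppose an embedding of a finite complex in $\R^n$ is smooth with injective differential on each closed simplex. Then its linear interpolants on suitable fine subdivisions are embeddings, and they converge to it uniformly together with their differentials \cite[\S\S8--9]{Munkres}.
\item[(F3)] A PL homeomorphism on a domain of $\R^3$ and its inverse can be approximated, uniformly and in $W^{1,p}$ and $W^{1,q}$ respectively, by a $C^\infty$ diffeomorphism and its inverse \cite[Thm.~A]{CDV}.
\item[(F4)] Consider finitely many events, each depending on at most five of a family of independent variables. Suppose that for each variable the probabilities of the events depending on it add up to at most $1/100$. Then with positive probability none of the events occurs. Conditioning on this at most doubles the expectation of a nonnegative function of eight or fewer variables. This is the local lemma in the form \cite[Thm.~1.1]{HSS}, with weights $2\mathbb P(A)$.
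\end{itemize}

\section{Balanced random triangulations}\label{sec:mesh}
Until Section \ref{sec:main} we fix $1\le p,q\le2$ and a homeomorphism $f:\Omega\to\Omega'$ with $f\in W^{1,p}_{\rm loc}$ and $f^{-1}\in W^{1,q}_{\rm loc}$. We also fix open sets $U\Subset V\Subset\Omega$, put $V'=f(V)$, and fix a possibly empty open set $O\Subset V$ such that $f=\Id$ near $\overline O$.

\subsection{The regular part of the deformation}
\begin{lem}\label{lem:lusin}
If $q=2$, then $f$ has finite distortion. If $f$ and $f^{-1}$ have finite distortion, then for each $\eta>0$ there are a compact set $E$ with $\overline O\subset E\subset V$ and a $C^1$ diffeomorphism $f_0$ defined near $E$, such that $f_0=f$ on $E$, $f_0=\Id$ near $\overline O$, and
\begin{equation}\label{eq:eta}
\int_{V\setminus E}|Df|^p+\int_{V'\setminus f(E)}|Df^{-1}|^q\le\eta .
\end{equation}
\end{lem}
\begin{proof}
Up to a null set, $\Omega$ is a countable disjoint union of compact pieces on which $f$ and $Df$ agree with a $C^1$ map and its differential. Let $H$ be the part of this union where $\det Df=0$, and let $P$ be the rest. The area formula gives $|f(H)|=0$, so $f(H)$ is $\mathcal H^2$-null in almost every plane $\{y_i=t\}$. If $q=2$, then $f^{-1}$ maps $\mathcal H^2$-null subsets of almost every such plane to $\mathcal H^2$-null sets \cite[Thm.~1.3]{CHM}. The coarea formula on the pieces then gives $\int_H|\nabla f_i|=0$, which is the first claim.

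On each piece of $P$, the map $f$ agrees locally with a $C^1$ diffeomorphism. Hence $f(P)$ coincides, up to a null set, with the mirror image of $P$. By finite distortion, $Df=0$ a.e.\ outside $P$ and $Df^{-1}=0$ a.e.\ outside $f(P)$. We can therefore obtain \eqref{eq:eta} by taking for $E$ the union of $\overline O$ and finitely many disjoint compact subsets of pieces of $P\cap V\setminus\overline O$. The corresponding $C^1$ maps form a local diffeomorphism near $E$. It is injective on $E$, hence also near $E$.
\end{proof}
From now on both maps have finite distortion, and $E$ and $f_0$ are fixed.

\subsection{Balanced scales}
A \emph{scale} is a positive function on $\R^3$ with Lipschitz constant at most $c_0=1/100$. Given $\theta>0$, choose bounded positive Lipschitz functions $\rho,\rho'$ with
\[
\rho=1\ \text{ and }\ \tfrac12\le\frac{(\rho'\circ f)^3}{|\det Df_0|}\le2\ \text{ on }E,\qquad
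\int_{V\setminus E}\rho^{-3}+\int_{V'\setminus f(E)}\rho'^{-3}\le\theta .
\]
To do so, first fix the values on $E$ and $f(E)$, and then let the functions grow quickly away from these sets. For small $\eps$, the functions $r_0=\eps\rho$ and $r_0'=\eps\rho'$ are scales. To a scale $r$ we associate the measure $\mu=r^{-3}dx$ on $V$, which counts cells of size $r$.

\begin{lem}\label{lem:balance}
For each $\kappa\in(0,1)$ there is $n_0$, depending only on $\kappa$, such that for small $\eps$ there are scales $r\le r_0$ and $r'\le r_0'$ with the following properties and their mirror images.
\begin{itemize}
\item[(a)] For each $y$ there is a ball $B$ of radius $\kappa r'(y)$ with $\mu\big(f^{-1}(B(y,3r'(y))\setminus B)\big)\le n_0$.
\item[(b)] $\int_{\R^3}(r^{-3}-r_0^{-3})\le C\theta\eps^{-3}$.
\item[(c)] $r\ge\min(r_0,c_0d)$, where $d=\dist(\cdot,\R^3\setminus O)$.
\end{itemize}
\end{lem}
\begin{proof}
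Start with $r=r_0$ and $r'=r_0'$. If (a) fails at $y$, put $t=r'(y)$, \emph{mark} the pair $(y,t)$, and replace $r'$ by
\[
\min\big(r',\ t/2+c_0|\cdot-y|\big).
\]
Do the same in the source if the mirror image of (a) fails, and repeat. Before the replacement we had $r'\le t+c_0|\cdot-y|$. So each mark increases $\int r'^{-3}$ by at most
\begin{equation}\label{eq:amort}
\int_{\R^3}\frac{3t/2}{(t/2+c_0|z-y|)^4}\,dz=C .
\end{equation}
If $(y_j,t_j)$ is marked after $(y_i,t_i)$ and $t_j\ge\frac34t_i$, then $|y_i-y_j|\ge t_i$. Thus marks of comparable size have bounded overlap.

Suppose that $k$ marks have been made in the source and $k'$ in the target. Let $\mu$ be the current measure, and let $\nu$ be the image under $f$ of $\mu-\mathbf 1_Er_0^{-3}dx$. By \eqref{eq:amort}, its total mass is $|\nu|\le\theta\eps^{-3}+Ck$. The image of $\mathbf 1_Er_0^{-3}dx$ is at most $2r_0'^{-3}dy$, so it gives mass at most $C$ to each $B(y_i,3t_i)$. Since $\mu$ only increases during the process, for large $n_0$ every target mark satisfies
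\begin{equation}\label{eq:spread}
\nu\big(B(y_i,3t_i)\setminus B\big)>n_0/2\quad\text{for all balls $B$ of radius }\kappa t_i .
\end{equation}

By averaging over translations, there is a translate of the dyadic system in which at least half of the balls $B(y_i,3t_i)$ lie in a cube $D_i$ of side between $100t_i$ and $200t_i$. For a dyadic cube $D$ put $\varphi(D)=\min(\nu(D),n_0/4)$. Let $\Delta(D)\ge0$ be the sum of $\varphi$ over the children of $D$, minus $\varphi(D)$. By telescoping, $\sum_D\Delta(D)\le|\nu|$.

Divide $D_i$ into dyadic cubes of diameter just below $\kappa t_i$. The sum of $\varphi$ over them is at least $n_0/2$. This follows from \eqref{eq:spread} directly if none has mass above $n_0/4$, and otherwise by applying \eqref{eq:spread} to a ball containing such a cube. Hence the values of $\Delta$ on the intermediate generations below $D_i$ add up to at least $n_0/4$. By bounded overlap, each cube is used for at most $C(\kappa)$ marks. Therefore
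\[
k'\le C(\kappa)\,n_0^{-1}\big(\theta\eps^{-3}+k\big).
\]
Take $n_0\ge2C(\kappa)$ and add the mirror inequality. This gives $k+k'\le2\theta\eps^{-3}$ at every stage. So the process stops, which proves (a), and (b) follows from \eqref{eq:amort}.

Property (c) and its mirror image hold initially. Suppose they hold when $(y,t)$ is marked. If $d(y)>10t$, then $B(y,3t)\subset O$, where $f=\Id$, and (c) gives $\nu(B(y,3t))\le C$. This contradicts \eqref{eq:spread} for large $n_0$. So $d(y)\le10t$, and then $t/2+c_0|\cdot-y|\ge c_0d$. Hence the property is preserved.
\end{proof}

\subsection{Choice of the vertices}
Take the maximal dyadic cubes whose side is at most the minimum of $r$ on them. Their sides are comparable to $r$, and touching cubes differ in size by at most a factor $2$. The barycentric subdivision of the resulting cell complex is a triangulation with finitely many shapes. Move each vertex $v$ by an independent random vector, uniformly distributed in the ball of radius $c_1r(v)$. Here $c_1$ is so small that the result is always a triangulation with uniformly nondegenerate simplices. Do the same, independently, with $r'$.

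For a simplex $\sigma$, let $x_\sigma$ be its barycenter before the perturbation, and put $\ell_\sigma=r(x_\sigma)$ and $B_\sigma=B(x_\sigma,3\ell_\sigma)\supset\sigma$. These balls have bounded overlap. We only use the finitely many simplices with $B_\sigma\subset V$ or $B_{\sigma'}\subset V'$. For small $\eps$, they include all simplices that interact with a fixed compact neighborhood $V_1\subset V$ of $\overline U\cup E$.

If $w\ge0$ is a Borel function and $\gamma$ is a fixed absolutely continuous curve, then
\begin{equation}\label{eq:avg}
\E\int_ew\le C\ell_e^{-2}\int_{B_e}w,\qquad
\E\sum_{t:\,\gamma(t)\in F'}w(t)\le C\ell_{F'}^{-1}\int_{\gamma^{-1}(B_{F'})}w\,|\gamma'|\,dt .
\end{equation}
To see this, fix the differences between the displacements of the vertices and integrate over a common translation. Then use Fubini's theorem in the first case and the one-dimensional area formula in the second.

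The same argument shows that the following holds almost surely, together with its mirror image. The map $f$ is absolutely continuous on each edge $e$. The curve $f(e)$ misses the target edges and has its endpoints off the target faces. It meets each face $F'$ in finitely many points, at which $\partial_ef$ exists and is transverse to $F'$. We call these points \emph{crossings}. For a Borel set $A\subset V$ we put
\[
L_e(A)=\sum_{F'}\ell_{F'}\,\#\big(A\cap e\cap f^{-1}(F')\big),\qquad L_e=L_e(V).
\]

Near $E$ we compare $f$ with the map $f_1$ that is affine on each source simplex and equals $f_0$ at the vertices. As $\eps\to0$, it is injective near $E$, and $Df_1-Df_0\to0$ uniformly. For a large constant $m=m(E)$, a point $x\in E$ and $0\le j\le9$, put
\[
N_j(x)=B(x,m^{j+1}\eps),\qquad N_j'(x)=B(f(x),m^{j+1}\eps),\qquad N=\bigcup_{x\in E}N_9(x).
\]
We say that a simplex \emph{lies in} one of these balls if it does so before the perturbation. We take $m$ so large that the following statements and their mirror images hold.
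\begin{itemize}
\item A simplex meeting $B(x,\eps)$ or $f_0(B(x,\eps))$ lies in $N_0(x)$ or $N_0'(x)$ respectively.
\item If $\sigma$ lies in $N_j(x)$ with $j\le8$, then the source simplices touching $\sigma$ lie in $N_{j+1}(x)$, and the target simplices within distance $\eps$ of $f_0(\sigma)$ lie in $N'_{j+1}(x)$.
\end{itemize}

Call $x\in E$ \emph{regular} if $r\ge r_0/2$ on $N_9(x)$ and $r'\ge r_0'/2$ on $N_9'(x)$. The simplices in these balls then have sizes between $c_E\eps$ and $C_E\eps$, with constants independent of $m$. Let $R$ be the set of regular points. It is not random. A point near $E$ with $r<r_0/2$ has a ball of radius $c_E\eps$ around it that contributes at least $c_E$ to the integral in Lemma \ref{lem:balance}(b), and likewise in the target. Hence
\begin{equation}\label{eq:R}
|E\setminus R|\le C_E\theta .
\end{equation}

\begin{lem}\label{lem:LLL}
For a suitable absolute constant $\kappa$, the law of the vertices can be conditioned on an event of positive probability so that the new expectation $\E^*$ has the following properties.
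\begin{itemize}
\item[(a)] $\E^*\xi\le2\E\xi$ for each $\xi\ge0$ that depends on at most eight vertices.
\item[(b)] Almost surely, $\dist(f_1(\sigma),\sigma')\ge c_E\eps$ whenever $\dim\sigma+\dim\sigma'\le2$ and the two simplices lie in $N_8(x)$ and $N_8'(x)$ for a regular $x$.
\item[(c)] For each Borel set $A\subset V$,
\[
\E^*\sum_e\ell_e^{3-p}L_e(A)^p\le C\int_A|Df|^p .
\]
The same holds with $1$ in place of $p$, and so do the mirror images.
\end{itemize}
\end{lem}
\begin{proof}
For a target face $F'$, let $B^{\rm ex}_{F'}$ be the ball given by Lemma \ref{lem:balance}(a) at $y=x_{F'}$. Put
\[
T(e,F')=\frac{\ell_{F'}}{\ell_e}\sum_x\frac1{|\partial_ef(x)|},
\]
where $x$ runs over the crossings of $e$ with $F'$ such that $f(x)\notin B^{\rm ex}_{F'}$. By \eqref{eq:avg},
\begin{equation}\label{eq:T}
\sum_{F'}\E\big[T(e,F')\mid e\big]\le C,\qquad
\sum_e\E\,T(e,F')\le C\mu\big(f^{-1}(B_{F'}\setminus B^{\rm ex}_{F'})\big)\le Cn_0 .
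\end{equation}
We exclude three kinds of events, and the mirror images of the first two:
\begin{itemize}
\item[(i)] a face $F'$ meets $B^{\rm ex}_{F'}$;
\item[(ii)] $T(e,F')>\Lambda$ for some given $e$ and $F'$;
\item[(iii)] $\dist(f_1(\sigma),\sigma')<\beta\eps$ for a given pair as in (b).
\end{itemize}
Each event depends on at most five vertices. For a fixed vertex, the probabilities of the events depending on it add up to at most $C\kappa$ for (i), $Cn_0/\Lambda$ for (ii) by \eqref{eq:T}, and $C_E\beta$ for (iii). We choose $\kappa$, then $\Lambda$, then $\beta$, so that (F4) applies. This gives (a) and (b).

For (c), put $S(e,F')=\ell_{F'}\sum_x|\partial_ef(x)|^{p-1}$, where $x$ runs over the crossings of $e$ with $F'$ that lie in $A$. When (i) is excluded, $T$ counts all crossings. H\"older's inequality and $p\le2$ then give
\[
\ell_e^{3-p}L_e(A)^p\le\ell_e^2\sum_{F'}S(e,F')\Big(\sum_{F''}T(e,F'')\Big)^{p-1}
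\le\ell_e^2\sum_{F'}S(e,F')\Big(1+\sum_{F''}T(e,F'')\Big).
\]
At most $C$ faces $F''$ share a vertex with $F'$, and for these we use $T\le\Lambda$. For the others we apply (a) to $S(e,F')T(e,F'')$. Under the original law its two factors are independent given $e$. By the first bound in \eqref{eq:T} and by \eqref{eq:avg},
\[
\E^*\,\ell_e^{3-p}L_e(A)^p\le C\ell_e^2\sum_{F'}\E\,S(e,F')\le C\ell_e^2\,\E\int_{e\cap A}|Df|^p\le C\int_{B_e\cap A}|Df|^p .
\]
It remains to sum over $e$.
\end{proof}

After rescaling by $\eps^{-1}$, the configurations allowed by (b) range over a compact family of transverse ones. So for small $\eps$ the maps $f_0$ and $f_1$ have the same incidences there. An edge crosses a given face at most once, and it does so for one map exactly when it does for the other. Each vertex lies in the same tetrahedron for both maps.

Call a regular point $x$ \emph{good} if the simplices lying in $N_7(x)$ satisfy the following conditions, and those lying in $N_7'(x)$ satisfy their mirror images.
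\begin{itemize}
\item[(G1)] The endpoints of each edge, and its crossings for $f$ and for $f_0$, belong to $E$.
\item[(G2)] For each face $F$, the sum of $\ell_{e'}^2$ over the points of $F\setminus E$ that $f$ maps to a target edge $e'$ is less than $\eps^2/m$.
\end{itemize}
By (G1), these edges have exactly the same crossings for $f$ as for $f_0$. Let $G$ be the set of good points.

\begin{lem}\label{lem:good}
$\E^*|N\setminus G|\le C_E\theta+o(1)$. For small $\eps$, the set $G$ contains any given compact subset of $O$.
\end{lem}
\begin{proof}
Let $e$ lie in $N_7(x)$ with $x$ regular. If its endpoints are in $E$ and $\int_{e\setminus E}|\partial_e(f-f_0)|\le\eps$, then $f(e)$ can only meet faces lying in $N_8'(x)$. So by \eqref{eq:avg}, Lemma \ref{lem:LLL}(a) and Markov's inequality, the expected number of edges that violate (G1) is at most
\[
C_E\,\eps^{-3}\int_{N\setminus E}(1+|Df|)=o(\eps^{-3}).
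\]
In the same way, the sums in (G2) have total expectation at most $C_E\eps^{-1}\int_{f(N\setminus E)}|Df^{-1}|=o(\eps^{-1})$. Hence the expected number of faces that violate (G2) is $o(\eps^{-3})$. The mirror conditions are treated alike. Each violation spoils a set of volume at most $C_E\eps^3$, so the first claim follows from \eqref{eq:R} and $|N\setminus E|=o(1)$. The second follows from Lemma \ref{lem:balance}(c), since $f=f_0$ on $O\subset E$.
\end{proof}

A simplex has \emph{level} $j$ if it lies in $N_j(x)$ or $N_j'(x)$ for some good $x$. Level $j$ implies level $j+1$. Call a simplex \emph{transitional} if it does not have level $0$, but either has level $4$ or meets $R$ (in the target, $f(R)$). Near each transitional simplex, or near its preimage under $f_0$, there is a ball of radius $\eps$ in $N$ without good points. Hence
\begin{equation}\label{eq:trans}
\#\{\text{transitional simplices}\}\le C_E\,\eps^{-3}|N\setminus G| .
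\end{equation}

\section{Piecewise linear maps with the same crossings}\label{sec:PL}
We now fix a position of the vertices that has all the almost sure properties above. A PL homeomorphism $h$ is \emph{in general position} if $h(\sigma)$ is transverse to $\sigma'$ for all simplices in use. Then $h(\sigma)\cap\sigma'$ is empty or a compact PL manifold of dimension $\dim\sigma+\dim\sigma'-3$, with boundary $(h(\partial\sigma)\cap\sigma')\cup(h(\sigma)\cap\partial\sigma')$.

\begin{lem}\label{lem:tame}
There is a PL homeomorphism $h:V\to V'$ in general position, arbitrarily close to $f$, that has the same number of crossings as $f$ for each pair $(e,F')$ and each pair $(F,e')$. Each vertex of either triangulation corresponds to a point of the same tetrahedron for $h$ as for $f$.
\end{lem}
\begin{proof}
Remove the finitely many crossing points of both kinds from $V$, and apply (F1) to the rest. With a small enough tolerance, we obtain a homeomorphism $h$ of $V$ that has the same crossing points as $f$ and is PL away from them. We make it PL near a crossing $z$ of $e$ with $F'$. The other kind is the mirror image.

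Let $W$ be a small ball around $y=h(z)$ that meets the target faces in a flat disk $\Pi\subset F'$. We take $W$ so small that it contains no image of a source vertex, meets no image of an edge other than $e$, and satisfies $h(e)\cap\Pi=\{y\}$. The curve $h(e)$ passes from one side of $\Pi$ to the other at $y$. Let $S_0$ be the image of the boundary of a tiny cube around $z$. It meets $h(e)$ in two points $y_\pm$. Among the PL spheres in $W\setminus\{y\}$ that are transverse to $\Pi$ and cross $h(e)$ exactly at $y_\pm$, choose a sphere $S$ with the fewest circles in $S\cap\Pi$. There is at least one circle, since $y_\pm$ are on opposite sides of $\Pi$.

Suppose some circle is innermost in $\Pi$ and its disk misses $y$. Cutting $S$ along this disk gives two spheres, each meeting $h(e)$ an even number of times. One of them therefore contains both $y_\pm$, and it has fewer circles. This is impossible, so all the circles are nested around $y$. By parity, each of them separates $y_+$ from $y_-$ on $S$. If there were two circles, we could take two that are consecutive in $\Pi$ and replace the annulus they bound in $S$ by the annulus they bound in $\Pi$. A small push would again reduce the number of circles. Hence there is exactly one.

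Thus $S$ bounds a PL ball $B$ that meets $\Pi$ in a disk $D$, and $h^{-1}(B)$ is a PL ball containing $z$. Take one of the two disks that $h^{-1}(\partial D)$ bounds in $h^{-1}(S)$ and push it slightly inside. The resulting PL disk crosses $e$ exactly once. Redefine $h$ on $h^{-1}(B)$ as a PL homeomorphism with the same boundary values that maps this disk onto $D$ and is affine near the new crossing. After treating all crossings in this way, a small perturbation gives general position.
\end{proof}

\begin{lem}\label{lem:pattern}
For small $\eps$, the map $h$ can be modified so that it remains PL and in general position, no crossing number increases, $\sup|h-f|=o(1)$, and the following holds. For simplices $\sigma,\sigma'$ of level $6$, the sets $h(\sigma)\cap\sigma'$ form a complex of PL balls isomorphic to the complex of convex cells $f_1(\sigma)\cap\sigma'$. Moreover, under $h$ a simplex of level $5$ meets only simplices of level $6$.
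\end{lem}
\begin{proof}
\step{Step 1: Circles bound harmless balls.}
Edges of level $7$ have the same crossings for $h$ as for $f_1$. So for faces $F,F'$ of level $7$, the set $h(F)\cap F'$ consists of circles and at most one arc. The arc is present exactly when $f_1(F)$ meets $F'$.

Let $F,F'$ have level $6$, and suppose $h(F)\cap F'$ contains a circle. Choose one that is innermost in $h(F)$, and let $D\subset h(F)$ and $D'\subset F'$ be the disks it bounds. The arcs in $h(F)$ just described, together with $h(\partial F)$, form a connected graph. Indeed, this graph is isomorphic to the $1$-skeleton of a convex subdivision of a triangle. The circle misses this graph, and so $D$ misses it. Consequently $D$ meets $F'$ only in its boundary, and it contains only crossings of the kind counted in (G2). In particular, $D$ misses the target edges of level $7$. In the same way, $D'$ contains only crossings counted in the mirror image of (G2).

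The sphere $D\cup D'$ bounds a PL ball $B$. We claim that $B$ contains no target vertex of level $7$. Otherwise, the union of the dual cells of the target vertices in $B$ has volume at least $c_E\eps^3$. Its boundary consists of cells dual to edges $e'$ that cross $D$, so by (G2) it has area at most $C\sum\ell_{e'}^2\le C\eps^2/m$. For $m$ large this contradicts the isoperimetric inequality. Hence $B$ misses all target edges of level $7$. By symmetry, $h^{-1}(B)$ misses all source edges of level $7$.

\step{Step 2: Removal of the circles.}
The connected set $F'\setminus D'$ contains $\partial F'$, so it lies outside $B$. Compose $h$ with a PL homeomorphism, supported near $B$, that pushes $B$ through $D'$ into a thin layer on the other side of $F'$. Consider the graph in which the images of the source faces meet the target faces. The move deletes the components of this graph that lie in $B$, including the chosen circle, and changes nothing else in it. The edges of level $7$ are not affected. After finitely many moves, no circles between faces of level $6$ remain.

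A face of level $6$ has its boundary outside $B$, so a move affects it only if it meets $\partial B$. It follows that no move enlarges the set of tetrahedra of the other triangulation that such a face meets. Hence, throughout the process, $B$ stays within distance $o(1)$ of $f(F)$, and $h^{-1}(B)$ within distance $o(1)$ of $F$. In particular $B\subset V'$, as used above. A move only affects points near $h^{-1}(B)$, and it leaves their images near $B$. So $\sup|h-f|=o(1)$.

\step{Step 3: The cells.}
We use induction on $k=\dim\sigma+\dim\sigma'-3$. For $k=0$ the two complexes agree. For $k\ge1$, the boundary of $h(\sigma)\cap\sigma'$ is by induction a $(k-1)$-sphere if $f_1(\sigma)$ meets $\sigma'$, and is empty otherwise. There are no closed components. For two faces this is Step 2. In all other cases one of the simplices is a tetrahedron, and the intersection is a submanifold of full dimension of the other. By the Schoenflies theorem, $h(\sigma)\cap\sigma'$ is a ball in the first case and empty in the second.

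Finally, let $\sigma$ have level $5$. The union of the target tetrahedra meeting $f_1(\sigma)$ contains the images of the vertices of $\sigma$. Its boundary consists of faces of level $6$ that miss $f_1(\sigma)$, and hence miss $h(\sigma)$. So this union contains $h(\sigma)$.
\end{proof}

From now on we identify the cells of Lemma \ref{lem:pattern} with their convex counterparts by a cellular PL homeomorphism.

\section{Deformation of the graph}\label{sec:graph}
\subsection{Collars and blocks}
Attach to each source tetrahedron $Q$ an external collar $\partial Q\times[0,2]$, with collar coordinate $u$, by gluing $\{u=2\}$ to $\partial Q$. Glue the enlarged tetrahedra to each other along $\{u=0\}$. Collapsing the collars defines a PL map $\pi$ from this space to the source. Define $u'$ and $\pi'$ in the same way in the target, and put
\[
Z=\{(a,b): h(\pi(a))=\pi'(b)\}.
\]
For a source simplex $\sigma$, let $\sigma^+\subset Z$ consist of the pairs with $a$ in the copy of $\sigma$. This copy is the enlarged tetrahedron if $\dim\sigma=3$, and lies in $\{u=0\}$ otherwise. The sets $\sigma'^+$ are defined in the same way. Below we use the simplices that meet $V_1$ or $f(V_1)$, together with their faces.

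If $\dim\sigma\le2$, then $\sigma^+$ is obtained from $\sigma$ by inserting collars along its intersection with the preimage of the target faces. By general position and the collaring theorem, it is a PL ball. For the same reason, $Q^+$ is the union of the collar $\partial Q^+\times[0,1]$ and a PL ball $Q^\circ$, its \emph{core}. We will construct homeomorphisms $X$ and $Y$ with $X(\sigma^+)=\sigma$ and $Y(\sigma'^+)=\sigma'$, and take $g=Y\circ X^{-1}$.

An edge $e^+$ contains one \emph{inserted interval} for each crossing, made of two copies of $\{0\le u'\le2\}$. A face $F^+$ contains two strips $\gamma\times[0,2]$ for each component $\gamma$ of each set $h(F)\cap F'$. Their union is the \emph{ribbon} of $F$. Parametrize $\gamma$ by $s\in[0,3]$ if it is an arc, and by $s\in\R/\mathbb Z$ if it is a circle. The strips then have coordinates $(s,u')$ in $F^+$, and coordinates $(s,u)$ in $F'^+$.

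We cut the strips of an arc at $s=1$ and $s=2$ into two \emph{end pieces} and a \emph{middle piece}. Each end of an arc is a crossing. If it lies on a source edge, its end piece is attached to the boundary in $F^+$ and to an interior vertex of the ribbon in $F'^+$. If it lies on a target edge, the roles are reversed.

The region $\{u\le1,\,u'\le1\}$, where the two kinds of collars overlap, is the union of the \emph{blocks}. These are the sets $I\times[0,1]^2$ with coordinates $(s,u,u')$, where $I$ is a third of an arc or a whole circle. There are four blocks for each $I$, one for each choice of tetrahedra $Q\supset F$ and $Q'\supset F'$.

\subsection{Parametrization of the faces}
\begin{lem}\label{lem:face}
Let $X:\partial F^+\to\partial F$ be a PL homeomorphism that maps each $e^+$ onto $e$ and is affine on the inserted intervals. Let $\lambda_0,\tau>0$. Then $X$ extends to a PL homeomorphism $F^+\to F$ that satisfies
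\begin{equation}\label{eq:face}
|\partial_sX|^2\le C\lambda J,\qquad|\partial_{u'}X|^2\le CJ/\lambda
\end{equation}
on the part $\{u'\le1\}$ of the ribbon. Here $J$ is the Jacobian of $X$ in the coordinates $(s,u')$, and:
\begin{itemize}
\item on an end piece attached to an inserted interval $I\subset\partial F^+$, we have $\lambda=\ell_F/|X(I)|$;
\item on all other pieces of arcs, $\lambda=1$ and $J\le C\ell_F^2$;
\item on the strips of circles, $\lambda=\lambda_0$ and $J\le\tau$.
\end{itemize}
\end{lem}
\begin{proof}
We put a conformal structure on $F^+$. Identify $\partial F$ with the unit circle $S^1$ at constant speed. Choose a collar $A$ of $\partial F^+$ that meets the ribbon exactly in the end pieces attached to the boundary. Identify $A$ with the flat cylinder $S^1\times[0,1]$ so that these pieces become the rectangles $X(I)\times[0,1]$.

Give each middle piece the Euclidean structure of its coordinates. At an interior vertex, a bounded number $k$ of arcs meet. Identify the end pieces there, by a PL map depending only on $k$, with a planar neighborhood of $k$ equally spaced segments that ends in $k$ rectangles. Glue all these charts by similarities.

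The two strips of a circle become a flat cylinder with coordinates $(\lambda_0s,u')$. Surround this cylinder, outside the ribbon, by an annulus of large modulus $M$. Extend the structure arbitrarily to the rest of $F^+$, constant on the triangles of some triangulation.

Let $\zeta$ be a conformal map of $F^+$ onto the closed unit disk that sends to $0$ a point outside $A$ and outside the ribbon. By reflection, $\zeta|_A$ extends to a univalent map of a fixed annulus that preserves the unit circle and omits $0$ and $\infty$. Such maps form a compact family, so $\zeta$ is bi-Lipschitz on $S^1$ with an absolute constant. We can therefore compose $\zeta$ with a map from the disk onto $F$ so as to restore the prescribed boundary values. This map can be taken bi-Lipschitz with an absolute constant after scaling by $\ell_F$, and smooth except at $0$ and at the three corners.

Conformality gives \eqref{eq:face}. Each point with $u'\le1$ in a piece outside $A$ is the center of a flat disk of definite radius. Since $|\zeta|\le1$, Cauchy's estimate gives $J\le C\ell_F^2$ there. The image of the cylinder of a circle has diameter tending to zero as $M\to\infty$, so Cauchy's estimate gives $J\le\tau$ on it for large $M$. Finally, make the map PL on $\{u'\le1\}$ by (F2), and extend it to the complementary regions by the planar Schoenflies theorem.
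\end{proof}

\subsection{Energy of the deformed graph}
We write $\sum^*$ for a sum over the edges that do not have level $0$.

\begin{prop}\label{prop:graph}
There are a PL embedding $g$ of a neighborhood of $\overline U\cup E$ and a set $W$ with $G\subset W\subset N$ and $f(G)\subset g(W)$, such that $g=f_1$ on $W$, $\sup|g-f|=o(1)$, and
\begin{equation}\label{eq:main}
\int_{U\setminus W}|Dg|^p\le C\sum\nolimits^*\ell_e^{3-p}L_e^p+C\Big(\sum\nolimits^*\ell_{e'}^2L_{e'}\Big)^{p/2}+C_E|N\setminus G|+\eps .
\end{equation}
The mirror inequality holds for $g^{-1}$ on $f(U)\setminus g(W)$. The set $W$ contains the source tetrahedra of level $0$.
\end{prop}
\begin{proof}
\step{Step 1: The maps near the good points.}
For simplices of level $3$, the sets $\sigma^+\cap\sigma'^+$ are convex cells with collars attached. They form a complex of balls isomorphic to that of the convex cells $\sigma\cap f_1^{-1}(\sigma')$. There are only finitely many combinatorial types, their number depending on $E$. By Lemma \ref{lem:LLL}(b), the convex cells are uniformly nondegenerate and of size comparable to $\eps$. We take $s$ affine on their arcs.

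Define a cellular PL homeomorphism $\Theta$ from the first complex to the second by induction on the dimension, affine on inserted intervals. At each stage the boundary map of a cell belongs, in barycentric coordinates, to a finite list, and we fix one extension for each member of the list. Then $\Theta/\eps$ is bi-Lipschitz with constant $C_E$ on each cell, with respect to the unit size coordinates on $Z$.

Put $X=\Theta$ on the source edges and faces of level $2$ and on the source tetrahedra of level $1$. Put $Y=f_1\circ\Theta$ on the target simplices of the same dimensions and levels. Let $W$ be the union of the sets $X(Q^+\cap Q'^+)$ for which both $Q$ and $Q'$ have level $1$. It has the stated properties.

\step{Step 2: The maps on the other simplices.}
On each remaining edge $e$, choose $X$ so that the interval inserted at a crossing with $F'$ is mapped affinely onto a segment of length $|e|\ell_{F'}/(2L_e)$. There is room for this, because $h$ has no more crossings than $f$. On the remaining faces use Lemma \ref{lem:face}.

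For a remaining tetrahedron $Q$ with barycenter $b_Q$, extend $X|_{\partial Q^+}$, transferred to $\partial Q^\circ$, to a PL homeomorphism $X_Q:Q^\circ\to Q$. If $Q$ has level $2$, we choose $X_Q$ with uniform constants as in Step 1. For a small $\delta>0$ put
\begin{equation}\label{eq:cone}
X(\xi,u)=b_Q+t\,\big(X(\xi)-b_Q\big),\quad t=1-(1-\delta)u,
\end{equation}
on the collar $\partial Q^+\times[0,1]$, and $X=b_Q+\delta(X_Q-b_Q)$ on the core. Define $Y$ in the same way, and let $g=Y\circ X^{-1}$. A point of $Q$ is mapped into a tetrahedron that meets $h(Q)$, so $\sup|g-f|=o(1)$.

\step{Step 3: Energy outside the blocks.}
We estimate $\int|Dg|^2$ on the sets $X(Q^+\cap Q'^+)$. Suppose exactly one of $Q,Q'$ has level $1$. Then both have level $2$, and the other one is transitional. Here $|DY|\le C_E\eps$ and $|DX^{-1}|\le C_E/|x-b_Q|$, so the integral is at most $C_E\eps^3$.

Suppose neither has level $1$. A point outside the blocks lies in one of the two cores. The image of $Q^\circ$ has volume $O(\delta^3)$, and $|Dg|=O(\delta^{-1})$ on it. On the part of the collar of $Q$ that lies in $Q'^\circ$, we have $|Dg|=O(\delta/t)$, and $1/t$ is square integrable uniformly in $\delta$. The implied constants depend on $h$ and on the face maps, but not on $\delta$. So both contributions tend to zero as $\delta\to0$.

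\step{Step 4: Energy on the blocks.}
Consider a block for which neither tetrahedron has level $1$. Write $\ell=\ell_F$ and $\ell'=\ell_{F'}$. Let $J,\lambda$ and $J',\lambda'$ be the quantities in \eqref{eq:face} for the two faces. By \eqref{eq:cone}, the volume element in the source is at most $C\ell t^2J\,ds\,du\,du'$. As functions of $x$, the block coordinates satisfy
\[
|\nabla u|^2\le\frac C{\ell^2},\qquad|\nabla s|^2\le\frac C{\lambda t^2J},\qquad|\nabla u'|^2\le\frac{C\lambda}{t^2J}.
\]
The mirror images of \eqref{eq:face} and \eqref{eq:cone} give
\[
|\partial_uY|^2\le CJ'/\lambda',\qquad|\partial_sY|^2\le C\lambda'J',\qquad|\partial_{u'}Y|^2\le C\ell'^2 .
\]
Therefore
\begin{equation}\label{eq:block}
\int_{X(\text{block})}|Dg|^2\le C\ell\int\Big(\frac{\lambda'}{\lambda}J'+\lambda\ell'^2+\frac{JJ'}{\lambda'\ell^2}\Big)\,ds\,du\,du'.
\end{equation}

For the blocks of circles, the total is as small as we wish if we choose first $\lambda_0$ and then $\tau$ small. Both are chosen before $\delta$.

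If one of the two faces has level $3$, then \eqref{eq:face} holds on both with $\lambda=\lambda'=1$ and constants $C_E$, and $J,J'\le C_E\eps^2$. Such a block costs at most $C_E\eps^3$. It lies in a transitional tetrahedron, and each of these contains at most $C_E$ blocks. By \eqref{eq:trans}, these blocks and the first case of Step 3 contribute at most $C_E|N\setminus G|$. The same bound holds for $|Dg|^p$, since the sets involved have volume at most $C_E\eps^3$ each.

For the other blocks $\lambda,\lambda'\ge c$, and at least one of the bounds $J\le C\ell^2$ and $J'\le C\ell'^2$ holds pointwise. Also $\int J\le C\ell^2$, and $a'=\int J'\le C\ell'^2$ is the area of the corresponding piece in $F'$. So \eqref{eq:block} is at most
\[
C\ell\,(\lambda\ell'^2+\lambda'a').
\]
Charge each end block to the edge on which that end of the arc lies, and each middle block to either end. These edges do not have level $0$, and each crossing accounts for at most $C$ blocks.

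A block charged to a source edge $e$ has $\lambda\le CL_e/\ell'$ and $\lambda'=1$, so it costs at most $C\ell\ell'L_e$. Together these blocks cost at most $C\ell_eL_e^2$. They lie in a set of volume $C\ell_e^3$, so by H\"older's inequality they contribute at most $C\ell_e^{3-p}L_e^p$ to $\int|Dg|^p$.

A block charged to a target edge $e'$ has $\lambda=1$ and $\lambda'\le CL_{e'}/\ell$, so it costs at most $C(\ell\ell'^2+L_{e'}a')$. The pieces within one face $F'$ do not overlap, so together these blocks cost at most $C\ell_{e'}^2L_{e'}$. Summing over $e'$ and applying H\"older's inequality on $V$ gives the second term of \eqref{eq:main}. The estimates for $g^{-1}$ are the mirror images of these.

\step{Step 5: Passage to a PL map.}
On a suitable triangulation of $Z$, both $X$ and $Y$ are smooth and nondegenerate on each closed simplex. By (F2) we may replace them by PL maps, changing the integrals by arbitrarily little. This does not change $g$ on $W$, where $X$ and $Y$ are already PL.
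\end{proof}

\section{Approximation and absence of a Lavrentiev gap}\label{sec:main}
\begin{thm}\label{thm:local}
Let $1\le p,q\le2$, and let $f:\Omega\to\Omega'$ be a homeomorphism between open subsets of $\R^3$ with $f\in W^{1,p}_{\rm loc}(\Omega;\R^3)$ and $f^{-1}\in W^{1,q}_{\rm loc}(\Omega';\R^3)$. Unless $p=q=2$, assume that $f$ and $f^{-1}$ have finite distortion. Then for each open $U\Subset\Omega$ there are embeddings $g_k$ of neighborhoods of $\overline U$, with images containing $f(\overline U)$, such that
\[
g_k\to f\ \text{ uniformly and in }W^{1,p}(U),\qquad g_k^{-1}\to f^{-1}\ \text{ uniformly and in }W^{1,q}(f(U)).
\]
The $g_k$ can be chosen PL, and they can be chosen to be $C^\infty$ diffeomorphisms onto their images. If $f=\Id$ near $\partial U$, the PL maps can be chosen equal to $\Id$ near $\partial U$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:lusin} and its mirror image, both maps have finite distortion in all cases. If $f=\Id$ near $\partial U$, let $O$ be a small neighborhood of $\partial U$. Otherwise let $O$ be empty. Choose $\eta$, $\theta$ and $\eps$ as in Section \ref{sec:mesh}.

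\step{Step 1: Choice of the triangulations.}
Write $L_e=L_e(V\setminus R)+L_e(R)$. The crossings in $R$ are crossings of $f_0$, so $L_e(R)\le C_E\eps$. An edge that has such a crossing and does not have level $0$ is transitional. By \eqref{eq:trans},
\[
\sum\nolimits^*\ell_e^{3-p}L_e^p\le C\sum_e\ell_e^{3-p}L_e(V\setminus R)^p+C_E|N\setminus G| .
\]
By \eqref{eq:eta} and \eqref{eq:R} we have $\int_{V\setminus R}|Df|^p\le\eta+C_E\theta$. Lemmas \ref{lem:LLL}(c) and \ref{lem:good} then show that the right hand side has expectation at most
\[
\omega:=C\eta+C_E\theta+o(1).
\]
The same argument with exponent $1$, followed by H\"older's inequality, gives $\E^*\sum^*\ell_e^2L_e\le C(\omega+\omega^{1/p})$. The mirror estimates hold too.

Choosing $\eta$, then $\theta$, then $\eps$ small, we can therefore find a position of the vertices for which $C_E|N\setminus G|$ and the right hand sides of \eqref{eq:main} and of its mirror image are all as small as we wish. Let $g$ be the map of Proposition \ref{prop:graph} for this position.

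\step{Step 2: Convergence.}
On $W$ we have $g=f_1$. Since $Df=Df_0$ a.e.\ on $E$,
\[
\int_W|Dg-Df|^p\le\int_E|Df_1-Df_0|^p+C_E\int_{N\setminus E}(1+|Df|^p)=o(1).
\]
Outside $W$, the integral of $|Dg|^p$ is small by Step 1. So is the integral of $|Df|^p$, because $G\subset W$ gives
\[
\int_{U\setminus W}|Df|^p\le\eta+C_E|N\setminus G| .
\]
The inverse is treated in the same way, using $g^{-1}=f_1^{-1}$ on $g(W)\supset f(G)$. Since $\sup|g-f|=o(1)$ on a fixed neighborhood of $\overline U$, the image of $g$ contains $f(\overline U)$, and $g^{-1}$ is uniformly close to $f^{-1}$ there.

If $O\neq\emptyset$, then by Lemma \ref{lem:good} the set $W$ contains a neighborhood of $\partial U$, and there $g=f_1=\Id$. This proves the PL statements. The smooth one follows from (F3).
\end{proof}

For a bounded Lipschitz domain $\Omega\subset\R^3$, let $\mathcal B_0^{p,q}$ be the class of homeomorphisms $f$ of $\overline\Omega$ that equal $\Id$ on $\partial\Omega$ and satisfy $f\in W^{1,p}(\Omega;\R^3)$ and $f^{-1}\in W^{1,q}(\Omega;\R^3)$. Unless $p=q=2$, we also require $f$ and $f^{-1}$ to have finite distortion.

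\begin{thm}\label{thm:global}
Let $1\le p,q\le2$ and $f\in\mathcal B_0^{p,q}$. Then there are homeomorphisms $g_k$ of $\Omega$, equal to $\Id$ near $\partial\Omega$, such that $g_k\to f$ in $W^{1,p}(\Omega)$ and $g_k^{-1}\to f^{-1}$ in $W^{1,q}(\Omega)$, and both converge uniformly. They can be chosen PL, and they can be chosen to be $C^\infty$ diffeomorphisms.
\end{thm}
\begin{proof}
Extend $f$ by the identity to $\R^3$. Since $\Omega$ is Lipschitz, the flow $\chi_t$ of a suitable smooth vector field satisfies $\chi_t(\overline\Omega)\subset\Omega$ for small $t>0$. The maps $\chi_t\circ f\circ\chi_t^{-1}$ satisfy the hypotheses of Theorem \ref{thm:local} and equal $\Id$ near $\partial\Omega$. As $t\to0$ they converge to $f$, together with their inverses, in all the stated senses. Apply Theorem \ref{thm:local} to them with $U=\Omega$. The resulting PL embeddings equal $\Id$ near $\partial\Omega$, so they map $\Omega$ onto itself.

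For the smooth statement we use, besides (F3), the fact that its proof in \cite{CDV} is local. It consists of modifications in small neighborhoods of faces, edges and vertices, and these need only be made where the map is not affine. So the identity is kept near $\partial\Omega$.
\end{proof}

\begin{cor}\label{cor:gap}
Let $1\le p,q\le2$, and let $\Phi,\Psi$ be Carath\'eodory integrands with $|\Phi(x,y,A)|\le C(1+|A|^p)$ and $|\Psi(y,x,A)|\le C(1+|A|^q)$. Then the functional
\[
\mathcal E[f]=\int_\Omega\Phi(x,f,Df)\,dx+\int_\Omega\Psi(y,f^{-1},Df^{-1})\,dy
\]
has the same infimum over $\mathcal B_0^{p,q}$, over its PL elements, and over its $C^\infty$ diffeomorphisms. In particular this holds for the total harmonic energy.
\end{cor}
\begin{proof}
By dominated convergence, $\mathcal E[g_k]\to\mathcal E[f]$ along the sequences of Theorem \ref{thm:global}.
\end{proof}

\begin{rem}[Other boundary data]
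Let $f_D$ be a smooth diffeomorphism defined near $\overline\Omega$. Applying Theorem \ref{thm:global} to $f_D^{-1}\circ f$ extends it, and Corollary \ref{cor:gap}, to homeomorphisms with boundary values $f_D$.
\end{rem}

\begin{rem}[Larger exponents]
The class of deformations used in \cite{Igl}, with $p=q>3$, is contained in $\mathcal B_0^{2,2}$. Theorem \ref{thm:global} therefore approximates its elements and their inverses in $W^{1,2}$, but not in the norm of that model. The restriction to $p,q\le2$ enters mainly through Lemma \ref{lem:face}, which relies on conformal invariance. For exponents $3$ and above, the cores in Proposition \ref{prop:graph} would no longer be negligible either. These cases remain open.
\end{rem}

\begin{rem}[General domains and degenerate maps]
The proof of Lemma \ref{lem:balance} needs a finite number of cells to start with. For this reason we do not obtain convergence up to the boundary of an arbitrary domain with no boundary condition. If $p<2$ or $q<2$, we also do not treat maps for which $Df$ or $Df^{-1}$ is singular and nonzero on a set of positive measure.
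\end{rem}

\end{document}
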